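\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\UU}{\mathbb{U}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Rc}[1]{\mathcal{R}_{#1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\title{Strongly Minimal Partial Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

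\begin{document}
\maketitle

\begin{abstract}
We prove that differentially closed fields of characteristic zero with at least two commuting derivations contain strongly minimal sets of infinite transcendence degree. In fact, a generic algebraic partial differential equation of positive order is strongly minimal if, and only if, it is non-linear. Every positive differential type below the number of derivations occurs, with every typical dimension. An explicit example is the forced Burgers equation $u_t+uu_x=x^2+tx$. Its distinct solutions and all their $x$-derivatives are algebraically independent over $\CC(x,t)$.
\end{abstract}

\tableofcontents

\section{Introduction}

A classical way to find solutions of a partial differential equation is to add compatible equations until a finite-dimensional family remains. Vessiot \cite{Vessiot} gave this procedure a geometric form, in which the families correspond to flat connections inside a distribution on the equation. Fesser and Seiler \cite{FS} made his construction rigorous and proved that an analytic involutive equation always has such connections.

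In differential algebra the added equations must be polynomial in the unknown function and its derivatives. Their coefficients, however, may be taken from any differential field. The extreme case is that no such equation selects an infinite set of solutions with infinite complement. The solution set is then called \emph{strongly minimal}: it has Morley rank one and Morley degree one. For ordinary differential equations this property is well studied. Poizat \cite{Poizat} conjectured that it holds for generic non-linear equations. DeVilbiss and Freitag \cite{DF} proved this for generic equations of sufficiently large degree, and Jaoui \cite{Jaoui} treated generic planar vector fields with constant coefficients.

With one derivation, a definable set has finite Morley rank if, and only if, its points generate differential fields of finite transcendence degree. With several derivations, finite transcendence degree still implies finite rank. The converse was left open by the comparisons of model-theoretic ranks with Kolchin's invariants in \cite{Freitag,McGrail,MPS,Suer}. In its basic form, the problem asks \emph{whether there is a strongly minimal set of infinite transcendence degree}. The closest result known to us is due to Kowalski \cite{Kowalski}, who recently found a minimal type of Morley rank $\omega$. This settles the corresponding question for the Lascar rank. But such a type lies in no set of finite Morley rank, and to our knowledge the problem for strongly minimal sets has remained open.

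In this article we solve it. For $n\geq2$ derivations we show that a generic equation of order $q\geq1$ and degree $d\geq2$ is strongly minimal (Corollary~\ref{cor:generic}). This is the analogue of Poizat's conjecture for partial differential equations, in all orders and degrees. It yields strongly minimal sets of every differential type $1\leq\tau<n$ and every typical dimension (Corollary~\ref{cor:types}). We also give an explicit example with polynomial coefficients (Theorem~\ref{thm:explicit}). In each of these cases, any number of distinct solutions are independent.

Our argument resembles the division, central to \cite{FS}, of the conditions for a compatible subsystem into an algebraic part, governed by the symbol, and a differential part. There it is used to construct subsystems; our aim is to exclude them. Applied to several copies of one equation, a comparison of symbols shows that generic solutions can be related only if two of them share characteristics. This reduces the problem from arbitrary coefficient fields to the field of definition. For our explicit example, what remains is the flatness condition for a Vessiot connection, and we show that it has no algebraic solution.

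We borrow several ideas. Linearisation by K\"ahler differentials goes back to Johnson \cite{Johnson}. Linearised equations are used to study forking in \cite{MPS,PZ} and, together with differentially transcendental coefficients, in \cite{DF}. The passage from the independence of distinct solutions to minimality is familiar from the ordinary case, see \cite{FJM}. The use of Airy's equation and a higher variational equation in our example follows Casale and Weil \cite{CW}, who used them to compute Malgrange pseudogroups.

The next two sections recall the required differential algebra and the properties of the symbol. Section~\ref{sec:indep} contains the independence theorem and Section~\ref{sec:exist} the existence theorem for strongly minimal sets. Two further sections treat the Burgers equation and its Vessiot connections. One longer computation is only outlined there and carried out in the appendix.

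\section{Differential fields and generic solutions}

All fields have characteristic zero. Differential fields carry $n\geq2$ commuting derivations $\partial_1,\dots,\partial_n$. We work in a large saturated differentially closed field $\UU$, and $k,K,L,F$ denote differential subfields of smaller cardinality. For a finite tuple $c$ we write $j_rc$ for the tuple of its derivatives up to order $r$, and $K\gen{c}$ for the differential field that it generates over $K$. Two tuples are \emph{conjugate} over $K$ if an automorphism of $\UU$ fixing $K$ maps one to the other.

We use the following standard consequences of quantifier elimination and saturation \cite{McGrail}. Tuples $c,c'$ are conjugate over $K$ if, and only if, $c\mapsto c'$ defines a differential $K$-isomorphism $K\gen{c}\to K\gen{c'}$. A tuple has finitely many conjugates over $K$ if, and only if, it is algebraic over the field $K$. An infinite definable subset of $\UU$ contains an element transcendental over any given $K$.

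\begin{definition}
An infinite definable set is \emph{strongly minimal} if each of its subsets definable with parameters from $\UU$ is finite or cofinite. The type of $c$ over $K$ has \emph{Lascar rank one} if $c$ is not algebraic over $K$ and, for every $L\supseteq K$, either $c$ is algebraic over $L$ or the fields $K\gen{c}$ and $L$ are algebraically independent over $K$.
\end{definition}

For large $r$, the function $\trdeg_KK(j_rc)$ is a polynomial in $r$, the \emph{Kolchin polynomial} of $c$ \cite{Kolchin}. If its leading term is $e\,r^\tau/\tau!$, then $\tau$ is the \emph{differential type} and $e$ the \emph{typical dimension}. The transcendence degree of $K\gen{c}$ over $K$ is infinite precisely when $\tau\geq1$.

Let $P\in K\{y\}$ be a differential polynomial of order $q\geq1$ in one indeterminate, whose derivatives we denote by $y_\mu$. We always assume that $P$ is absolutely irreducible, and we write $\Sigma(P)\subseteq\UU$ for its solution set. Fix a ranking of the derivatives which respects their order, and let $y_\nu$ be the highest one in $P$. The derivatives of $y_\nu$, including $y_\nu$, are called \emph{principal} and all others \emph{parametric}. The number of parametric derivatives of order at most $r$ is
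\begin{equation}\label{eq:omega}
 \omega(r)=\binom{n+r}{n}-\binom{n+r-q}{n},
\end{equation}
where the second term is zero for $r<q$.

\begin{definition}
Solutions $u_1,\dots,u_N\in\Sigma(P)$ are \emph{independent} over $K$ if all their parametric derivatives together are algebraically independent over $K$. For $N=1$ we call the solution \emph{generic} over $K$.
\end{definition}

An equivalent condition is
\begin{equation}\label{eq:count}
 \trdeg_KK(j_ru_1,\dots,j_ru_N)=N\omega(r)\qquad\text{for all }r\geq0 .
\end{equation}
Indeed, either condition makes each $j_qu_i$ a generic point of the hypersurface $P=0$. Hence the separant $\partial P/\partial y_\nu$ does not vanish at $u_i$. The prolonged equations then make each principal derivative algebraic over the parametric derivatives of at most the same order.

Over every $L\supseteq K$, generic solutions exist and are all conjugate. They are the generic zeros of the general component of $P$ \cite[Chapter~IV]{Kolchin}. They have differential type $n-1$ and typical dimension $q$.

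\begin{lemma}\label{lem:sm}
The set $\Sigma(P)$ is strongly minimal if, and only if, for every $L\supseteq K$ each solution is algebraic or generic over $L$.
\end{lemma}

\begin{proof}
There are infinitely many generic solutions over any $L$. If a solution is neither algebraic nor generic over $L$, then a non-zero polynomial over $L$ in the parametric derivatives vanishes on it and on its infinitely many conjugates. This polynomial vanishes on no generic solution, so $\Sigma(P)$ is not strongly minimal.

Conversely, suppose that a subset definable over $L$ and its complement are both infinite. Each contains a solution transcendental over $L$. These two solutions are not conjugate over $L$, so one of them is not generic.
\end{proof}

The following count will allow us to remove the field $L$ from this criterion.

\begin{lemma}\label{lem:conj}
Let $c$ be a tuple which is not algebraic over $K$. Assume that, for any distinct conjugates $c_1,\dots,c_N$ of $c$ over $K$, the fields $K\gen{c_1},\dots,K\gen{c_N}$ are algebraically independent over $K$. Then the type of $c$ over $K$ has Lascar rank one.
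\end{lemma}

\begin{proof}
Suppose that $K\gen{c}$ and $L$ are not algebraically independent over $K$. Then there are an integer $r$ and a finitely generated field extension $K'\subseteq L$ of $K$ such that $j_rc$ has transcendence degree $w$ over $K$ and at most $w-1$ over $K'$. For distinct conjugates $c_1,\dots,c_N$ of $c$ over $L$ we obtain
\[
 Nw=\trdeg_KK(j_rc_1,\dots,j_rc_N)\leq\trdeg_KK'+N(w-1).
\]
Thus $N\leq\trdeg_KK'$, and $c$ is algebraic over $L$.
\end{proof}

\section{The symbol and the linearised equation}

Let $u\in F$ be a solution, where $F\supseteq K$. We denote by $\D=F[\partial_1,\dots,\partial_n]$ the ring of linear differential operators. It is filtered by the order, with $\gr\D=F[\xi]=F[\xi_1,\dots,\xi_n]$.

\begin{definition}
The \emph{linearisation} and the \emph{symbol} of $P$ at $u$ are
\[
 \ell_u=\sum_{|\mu|\leq q}\frac{\partial P}{\partial y_\mu}(u)\,\partial^\mu\in\D,
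 \qquad
 \sigma_u=\sum_{|\mu|=q}\frac{\partial P}{\partial y_\mu}(u)\,\xi^\mu\in F[\xi].
\]
We write $M_u$ for the left module $\D/\D\ell_u$ with its quotient filtration.
\end{definition}

Assume that $\sigma_u\neq0$, as is the case for a generic solution. Since $F[\xi]$ is a domain, we have $\gr M_u=F[\xi]/(\sigma_u)$. In particular, the elements of order at most $r$ in $M_u$ form a vector space of dimension $\omega(r)$.

The space $\Omega_{F/K}$ of K\"ahler differentials is a $\D$-module, with $\partial_i(a\,db)=\partial_ia\,db+a\,d(\partial_ib)$ \cite{Johnson}. Applying $d$ to $P(u)=0$ gives $\ell_u\,du=0$. Thus $1\mapsto du$ defines a homomorphism $M_u\to\Omega_{F/K}$.

\begin{lemma}\label{lem:kaehler}
Solutions $u_1,\dots,u_N\in F$ with non-zero symbols are independent over $K$ if, and only if, the homomorphism
\begin{equation}\label{eq:map}
 M_{u_1}\oplus\dots\oplus M_{u_N}\longrightarrow\Omega_{F/K}
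\end{equation}
is injective.
\end{lemma}

\begin{proof}
The elements of order at most $r$ on the left form a space of dimension $N\omega(r)$. Its image is spanned by the differentials of the entries of $j_ru_1,\dots,j_ru_N$. In characteristic zero, the dimension of this span is the transcendence degree in \eqref{eq:count}.
\end{proof}

The next lemma is the algebraic condition that every relation between solutions must satisfy. It is a form of the invariance of the characteristic variety of a filtered module, and we include the short standard argument.

\begin{lemma}\label{lem:symbol}
Let $u,v\in F$ be solutions whose symbols are non-zero and coprime. Then every $\D$-linear map from a submodule of $M_u$ to $M_v$ is zero.
\end{lemma}

\begin{proof}
Let $\varphi\colon E\to M_v$ be such a map, and give $E\subseteq M_u$ the induced filtration. The ideal $\gr E$ of $F[\xi]/(\sigma_u)$ is generated by the initial forms of finitely many elements $e_1,\dots,e_s\in E$. By induction on the order, every $e\in E$ can be written as $\sum A_ie_i$ with $\ord A_i\leq\ord e-\ord e_i$. Hence there is a constant $c$ with
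\[
 \ord\varphi(e)\leq\ord e+c\qquad\text{for all }e\in E .
\]

Suppose that $e'=\varphi(e)\neq0$, and let $g\in F[\xi]/(\sigma_v)$ be its non-zero initial form. Since $\sigma_u$ annihilates $\gr M_u$, the operator $\ell_u$ raises orders in $M_u$ by at most $q-1$. For large $m$ it follows that
\[
 \ord(\ell_u^me')=\ord\varphi(\ell_u^me)\leq\ord e+m(q-1)+c<\ord e'+mq .
\]
This means that $\sigma_u^mg=0$ in $F[\xi]/(\sigma_v)$. But $\sigma_u$ is not a zero divisor in this ring, as it is coprime to $\sigma_v$.
\end{proof}

\section{The independence theorem}\label{sec:indep}

A relation between solutions may involve any number of them and derivatives of any order. Nevertheless, it suffices to compare their symbols in pairs.

\begin{theorem}\label{thm:indep}
Let $u_1,\dots,u_N$ be solutions of $P=0$, each of them generic over $K$. If their symbols are pairwise coprime, then they are independent over $K$.
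\end{theorem}

\begin{proof}
Put $F=K\gen{u_1,\dots,u_N}$ and suppose that \eqref{eq:map} is not injective. Choose a minimal set $I\subseteq\{1,\dots,N\}$ such that the restriction of \eqref{eq:map} to $\bigoplus_{i\in I}M_{u_i}$ has a non-zero kernel $E$. Since each $u_i$ is generic, Lemma~\ref{lem:kaehler} shows that $I$ contains two different indices $i$ and $j$. By the minimality of $I$, the projections $E\to M_{u_i}$ and $E\to M_{u_j}$ are injective. Thus a non-zero submodule of $M_{u_i}$ embeds into $M_{u_j}$, contrary to Lemma~\ref{lem:symbol}.
\end{proof}

\begin{corollary}\label{cor:descent}
Assume that any two distinct solutions which are generic over $K$ have coprime symbols. Then their type over $K$ has Lascar rank one. Moreover, $\Sigma(P)$ is strongly minimal if, and only if, every solution is algebraic or generic over $K$.
\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{thm:indep} and Lemma~\ref{lem:conj}. It says that a solution which is generic over $K$ is algebraic or generic over each $L\supseteq K$. Now apply Lemma~\ref{lem:sm}.
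\end{proof}

Before turning to strongly minimal sets, we note that types of Lascar rank one and infinite transcendence degree, such as that of \cite{Kowalski}, arise from a large class of equations. For a generic solution $u$, divide $\sigma_u$ by a fixed one of its non-zero coefficients, and let $\chi(u)$ be the resulting tuple of coefficients. It describes the characteristic variety of $u$.

\begin{corollary}\label{cor:char}
Let $u$ be generic over $K$. If $\sigma_u$ is absolutely irreducible and $\chi(u)$ is not algebraic over $K$, then the type of $\chi(u)$ has Lascar rank one, differential type $n-1$ and typical dimension $q$.
\end{corollary}

\begin{proof}
Distinct conjugates of $\chi(u)$ come from generic solutions whose symbols are irreducible and not proportional, hence coprime. So the first claim follows from Theorem~\ref{thm:indep} and Lemma~\ref{lem:conj}.

Put $F=K\gen{u}$ and let $c$ be a transcendental entry of $\chi(u)$. Then $dc$ is a non-zero element of $\Omega_{F/K}\cong M_u$. Since $\gr M_u$ is a domain, its derivatives up to order $r$ span a space of dimension at least $\omega(r)$. Therefore $\omega(r)\leq\trdeg_KK(j_r\chi(u))\leq\omega(r+q)$.
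\end{proof}

\begin{example}
For $n\geq3$, the minimal hypersurface equation has the irreducible symbol $(1+|\nabla u|^2)|\xi|^2-(\nabla u\cdot\xi)^2$. The eigenvalues of this form are $1+|\nabla u|^2$, with multiplicity $n-1$, and $1$. So $\chi(u)$ determines $\nabla u$ up to sign. Hence the gradient of a generic solution has Lascar rank one over $\QQ$.
\end{example}

\section{The existence theorem for strongly minimal sets}\label{sec:exist}

By Corollary~\ref{cor:descent}, we must now exclude special solutions over the field of definition. A differentially transcendental right side does this at once.

\begin{lemma}\label{lem:forcing}
Let $P=R-b$, where $R\in k\{y\}$ and $b$ is differentially transcendental over $k$. Then every solution of $P=0$ is generic over $K=k\gen{b}$.
\end{lemma}

\begin{proof}
If $u$ is a solution, then $F=k\gen{u}$ contains $b$. Thus $u$ is differentially transcendental over $k$. It follows that $\sigma_u\neq0$ and that $\Omega_{F/k}$ is the free $\D$-module on $du$. In this module $db=\ell_u\,du$. Hence $\Omega_{F/K}=\Omega_{F/k}/\D\,db\cong M_u$, and Lemma~\ref{lem:kaehler} applies.
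\end{proof}

\begin{example}\label{ex:burgers}
Let $b$ be differentially transcendental over $\QQ$ and consider
\[
 \partial_1y+y\,\partial_2y=b .
\]
The symbol at $u$ is $\xi_1+u\xi_2$, so distinct solutions have coprime symbols. By Lemma~\ref{lem:forcing} and Corollary~\ref{cor:descent}, the solution set is strongly minimal. Its differential type is $n-1$, so this already answers the question of the introduction.
\end{example}

For a general equation, a second transcendental coefficient separates the symbols.

\begin{definition}
A polynomial $Q\in k\{y\}$ of order $q\geq1$ has \emph{no fixed characteristics} if its symbol $\sum_{|\mu|=q}(\partial Q/\partial y_\mu)\,\xi^\mu\in k\gen{y}[\xi]$ has no non-constant factor in $k[\xi]$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $Q\in k\{y\}$ have no fixed characteristics, and let $a,b$ be differentially independent over $k$. Then the equation
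\begin{equation}\label{eq:main}
 Q(y)=ay+b
\end{equation}
defines a strongly minimal set. Any finitely many distinct solutions are independent over $K=k\gen{a,b}$, and each has the Kolchin polynomial \eqref{eq:omega}.
\end{theorem}

\begin{proof}
Since $q\geq1$, the polynomials $Q$ and $y$ define a dominant map to the plane. By Bertini's theorem, the preimage of a generic line under such a map is geometrically integral \cite[Th\'eor\`eme~6.3]{Jouanolou}. Thus $P=Q-ay-b$ is absolutely irreducible. Lemma~\ref{lem:forcing}, applied over $k\gen{a}$, shows that every solution is generic over $K$.

Let $u\neq v$ be solutions. Then
\[
 a=\frac{Q(u)-Q(v)}{u-v},\qquad b=Q(u)-au .
\]
So $k\gen{u,v}$ contains $a$ and $b$, and $u,v$ are differentially independent over $k$. Let $g$ be the greatest common divisor of $\sigma_u$ and $\sigma_v$ in $k\gen{u,v}[\xi]$, scaled so that one coefficient is $1$. As $g$ divides $\sigma_u\in k\gen{u}[\xi]$, its coefficients are algebraic over $k\gen{u}$. They lie in $k\gen{u}$, because $k\gen{u,v}$ is purely transcendental over this field. In the same way they lie in $k\gen{v}$, and hence in $k$. Since $Q$ has no fixed characteristics, $g=1$. Theorem~\ref{thm:indep} and Corollary~\ref{cor:descent} now give the claims.
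\end{proof}

\begin{remark}
The assumption on $Q$ cannot be dropped. Given three distinct solutions of the Riccati equation $\partial_1y-y^2=ay+b$, every element which has a constant cross-ratio with them is again a solution. This gives an infinite family of transcendence degree one.
\end{remark}

We call an equation \emph{generic of order $q$ and degree $d$} if it is a linear combination of all monomials of degree at most $d$ in the $y_\mu$ with $|\mu|\leq q$, with coefficients that are differentially independent over $\QQ$.

\begin{corollary}\label{cor:generic}
A generic equation of order $q\geq1$ and degree $d\geq1$ in $n\geq2$ derivations is strongly minimal if, and only if, $d\geq2$. In this case any finitely many distinct solutions are independent.
\end{corollary}

\begin{proof}
Let $d\geq2$. Write the equation in the form \eqref{eq:main}, where $k$ is generated by all coefficients except those of $1$ and $y$. For $|\mu|=q$, let $c_\mu$ and $c'_\mu$ be the coefficients of $y_\mu$ and $yy_\mu$. A factor of the symbol which lies in $k[\xi]$ divides the coefficient of every monomial in $y$ and its derivatives. In particular, it divides $\sum c_\mu\xi^\mu$ and $\sum c'_\mu\xi^\mu$. These are two independent generic forms in at least two variables, so they are coprime, and Theorem~\ref{thm:main} applies.

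For $d=1$, take solutions $u\neq v$. The solutions $u+c(v-u)$ with constant $c$ form an infinite definable set which contains no generic solution over $K\gen{u,v}$.
\end{proof}

\begin{corollary}\label{cor:types}
For all $1\leq\tau<n$ and $q\geq1$ there is a strongly minimal subset of $\UU$ whose points have differential type $\tau$ and typical dimension $q$ over its field of definition.
\end{corollary}

\begin{proof}
Take a generic equation of order $q$ and degree two in $\partial_1,\dots,\partial_{\tau+1}$. Let the remaining derivations vanish on its coefficient field $K$, and add the equations $\partial_iy=0$ for $i>\tau+1$. Any solution field for the first $\tau+1$ derivations becomes one for this system if the other derivations are set to zero. So the system has infinitely many solutions in $\UU$.

Corollary~\ref{cor:generic}, applied to the first $\tau+1$ derivations, shows that distinct solutions are independent over $K$ and have the stated invariants. By Lemma~\ref{lem:conj}, a solution $u$ which is transcendental over $L\supseteq K$ has algebraically independent parametric derivatives over $L$. This determines $L\gen{u}$ up to isomorphism, so all such solutions are conjugate over $L$. Strong minimality follows as in Lemma~\ref{lem:sm}.
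\end{proof}

The bound on $\tau$ is sharp, as a set of differential type $n$ has infinite Morley rank \cite{McGrail}.

\section{Flat Vessiot connections}

We now look for an example with polynomial coefficients. Let $n=2$ and $K=\CC(x,t)$, with the derivations $\partial_x$ and $\partial_t$. For $f\in\CC[x,t,y]$ we consider the equation
\begin{equation}\label{eq:burgers}
 \partial_ty+y\,\partial_xy=f(x,t,y).
\end{equation}
As in Example~\ref{ex:burgers}, distinct solutions have coprime symbols. We take the $y_j=\partial_x^jy$ as parametric derivatives. On the ring $\CC[x,t,y_0,y_1,\dots]$ we have the formal derivative $D_x=\partial_x+\sum_jy_{j+1}\partial_{y_j}$ and the characteristic field
\begin{equation}\label{eq:C}
 C=\partial_t+y_0\partial_x+\sum_{j\geq0}g_j\partial_{y_j},
 \qquad g_0=f,\quad g_{j+1}=D_xg_j-y_1y_{j+1}.
\end{equation}
They satisfy $[C,D_x]=-y_1D_x$. Evaluation at a solution $u$ turns $C$ into $\partial_t+u\partial_x$. Note that $g_j$ has order at most $j$, so that $C$ does not raise the order.

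For $r\geq1$, the prolonged equation $\Rc{r}$ has the coordinates $x,t,y_0,\dots,y_r$. Its Vessiot distribution $\V[\Rc{r}]$ consists of the contact vectors tangent to $\Rc{r}$ and is spanned by
\[
 X=\partial_x+\sum_{j<r}y_{j+1}\partial_{y_j},\qquad C,\qquad Y=\partial_{y_r}.
\]
The field $Y$ spans the vertical part, and a \emph{Vessiot connection} is a complement to it. The connection is \emph{flat} if this complement is closed under the Lie bracket. Following \cite{FS}, we write its generators as $U_1=X+\zeta Y$ and $U_2=C+\eta Y$. Modulo $\V[\Rc{r}]$ we have $[U_2,U_1]\equiv\eta\,\partial_{y_{r-1}}$, so the algebraic condition for flatness is $\eta=0$. Then
\[
 [U_2,U_1]=-y_1U_1+\bigl(C\zeta-g_{r+1}|_{y_{r+1}=\zeta}\bigr)Y .
\]
The differential condition therefore says that $C$ is tangent to the hypersurface $y_{r+1}=\zeta$. If $\zeta$ is algebraic, this means that the irreducible polynomial $\Phi$ defining the hypersurface divides $C\Phi$. A non-constant polynomial with this property is called a \emph{Darboux polynomial} of the derivation.

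\begin{example}
For $f=0$ we have $g_2=-3y_1y_2$, so $\zeta=0$ defines a flat connection on $\Rc{1}$. Its leaves include the solutions $(x+c_1)/(t+c_2)$ with constants $c_1,c_2$. Thus the unforced equation is not strongly minimal, although its generic type has Lascar rank one by Corollary~\ref{cor:descent}.
\end{example}

The differential condition becomes simpler if we label the characteristics by a parameter $s$. Let $\Lambda=\CC[t,x_0,p_0,x_1,p_1,\dots]$, and let $D_s$ be the derivation with $D_st=0$, $D_sx_j=x_{j+1}$ and $D_sp_j=p_{j+1}$. It commutes with
\[
 \widetilde C=\partial_t+\sum_{j\geq0}\Bigl(p_j\partial_{x_j}+D_s^j\bigl(f(x_0,t,p_0)\bigr)\partial_{p_j}\Bigr).
\]
We give $x_j$ and $p_j$ the \emph{weight} $j$ and $t$ the weight zero. The derivation $\widetilde C$ preserves weights.

\begin{lemma}\label{lem:darboux}
Let $u$ be a solution of \eqref{eq:burgers} which is not generic over $K$. Let $r\geq0$ be minimal such that $u,\partial_xu,\dots,\partial_x^ru$ are algebraically dependent over $K$. Then $\widetilde C$ has a Darboux polynomial in $\Lambda$ which is homogeneous of some weight $w\geq r$.
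\end{lemma}

\begin{proof}
The kernel of the evaluation at $u$ in $\CC[x,t,y_0,\dots,y_r]$ is a prime ideal of height one. It is generated by a polynomial $\Phi$ which involves $y_r$. Since $C$ does not raise the order, $C\Phi$ lies in the same kernel. Thus $\Phi$ divides $C\Phi$.

Define a homomorphism $\iota$ into $\Lambda[x_1^{-1}]$ by
\[
 \iota(t)=t,\qquad\iota(x)=x_0,\qquad\iota(y_j)=(x_1^{-1}D_s)^jp_0 .
\]
It turns $D_x$ into $x_1^{-1}D_s$, and $[\widetilde C,x_1^{-1}D_s]=-\iota(y_1)\,x_1^{-1}D_s$. Induction with \eqref{eq:C} therefore gives $\iota\circ C=\widetilde C\circ\iota$. Each $\iota(y_j)$ has weight zero and equals $p_j/x_1^j$ plus terms which involve no $p_i$ with $i\geq j$. Hence $\iota(\Phi)$ has weight zero and involves $p_r$.

Write $\iota(\Phi)=x_1^{-w}\Psi$, where $\Psi\in\Lambda$ is not divisible by $x_1$. Then $\Psi$ is homogeneous of weight $w$ and involves $p_r$, so that $w\geq r$. It divides $\widetilde C\Psi$ in $\Lambda[x_1^{-1}]$ and, being coprime to $x_1$, also in $\Lambda$.
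\end{proof}

\section{The existence theorem for polynomial coefficients}

It remains to find a right side for which the differential condition cannot be met.

\begin{proposition}\label{prop:nodarboux}
For $f=x^2+tx$, the derivation $\widetilde C$ has no Darboux polynomial in $\Lambda$.
\end{proposition}

Appendix~\ref{app:proof} contains the proof, which runs as follows. The characteristics satisfy $\ddot x=tx+x^2$, and the linear part of this equation is Airy's equation. A degree count and the Galois group of Airy's equation show that a Darboux polynomial is a first integral. The quadratic term then forces its lowest non-constant part to be invariant under all cubic Hamiltonians of the plane. These generate so many vector fields that no such invariant exists.

\begin{theorem}\label{thm:explicit}
The equation
\[
 \partial_tu+u\,\partial_xu=x^2+tx
\]
defines a strongly minimal set. If $u_1,\dots,u_N$ are distinct solutions in any differential field containing $\CC(x,t)$, then the elements $\partial_x^ju_i$ with $1\leq i\leq N$ and $j\geq0$ are algebraically independent over $\CC(x,t)$.
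\end{theorem}

\begin{proof}
The differential field generated by the $u_i$ embeds into $\UU$ over $K=\CC(x,t)$. By Lemma~\ref{lem:darboux} and Proposition~\ref{prop:nodarboux}, every solution is generic over $K$. Distinct solutions have coprime symbols, so Theorem~\ref{thm:indep} and Corollary~\ref{cor:descent} apply.
\end{proof}

In particular, the independence statement holds for any distinct meromorphic solutions on a domain in $\CC^2$. From this one example we obtain many others.

\begin{corollary}
Let $d\geq2$, and let $f\in\CC[x,t,y]$ be a linear combination of all monomials of degree at most $d$, with coefficients algebraically independent over $\QQ$. Then \eqref{eq:burgers} defines a strongly minimal set.
\end{corollary}

\begin{proof}
Otherwise, by Corollary~\ref{cor:descent}, some solution is neither algebraic nor generic over $K$. Lemma~\ref{lem:darboux} then applies with $r\geq1$ and gives a Darboux polynomial of weight $w\geq1$ and of some total degree $e$. Let $W\subset\Lambda$ be the space of polynomials of weight $w$ and degree at most $e$. Let $E\subset\Lambda$ be the space of those of weight zero and degree at most $d-1$. Both are finite-dimensional, and $E$ contains the cofactor.

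For a right side $g$ of degree at most $d$, write $\widetilde C_g$ for the associated derivation. Multiplication by a non-zero $\Psi\in W$ is injective on $E$. Hence the condition $\widetilde C_g\Psi\in\Psi E$ is expressed by the vanishing of minors. It defines a closed subvariety over $\QQ$ of the product of the space of right sides with $\mathbb{P}(W)$. The projection to the first factor is closed, is defined over $\QQ$ and contains $f$. So it contains every $g$, including $x^2+tx$. As $w\geq1$, the non-zero elements of $W$ are not constant, and this contradicts Proposition~\ref{prop:nodarboux}.
\end{proof}

\begin{remark}
Equation \eqref{eq:burgers} is analytic and involutive, so it has local analytic flat Vessiot connections by \cite{FS}. If it is strongly minimal, then no flat connection on any $\Rc{r}$ has a coefficient $\zeta$ which is algebraic over $L(y_0,\dots,y_r)$, whatever the differential field $L\supseteq K$. Otherwise the commuting fields $U_1$ and $C-y_0U_1$ would make $L(y_0,\dots,y_r,\zeta)$ a differential field in which $y_0$ is a solution of transcendence degree $r+1$ over $L$. This is excluded by Lemma~\ref{lem:sm}.
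\end{remark}

\section{Conclusions}

With several derivations, finite Morley rank does not imply finite transcendence degree. Below differential type $n$, the differential type and the typical dimension give no lower bound for the Morley rank beyond the trivial one. Moreover, this behaviour is generic among non-linear equations.

The mechanism has no counterpart for ordinary differential equations, whose projective characteristic variety is empty. For a partial differential equation, each solution carries a characteristic hypersurface, and a relation between generic solutions forces two of these hypersurfaces to have a common component. This is why the proof of Corollary~\ref{cor:generic} needs only two solutions and works in every degree $d\geq2$.

Our results have two limits. Theorem~\ref{thm:indep} says nothing about semilinear equations, since all their solutions have the same symbol. There one needs finer invariants of the linearisation. Also, we have constructed examples with polynomial coefficients only for differential type one; those of higher type use differentially transcendental coefficients.

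\appendix

\section{Proof of Proposition \ref{prop:nodarboux}}\label{app:proof}

Let $A,B$ be solutions of Airy's equation $z''=tz$ with $AB'-A'B=1$, and put $\A=\CC[t,A,B,A',B']$. We use the classical fact that the differential Galois group of this equation over $\CC(t)$ is $\SL_2(\CC)$, see \cite{Kaplansky,PS}. Hence $\A$ has transcendence degree three over $\CC(t)$, and the Wronskian relation generates all relations. In other words, $\A\cong\CC[t]\otimes\CC[\SL_2]$. The Galois group acts by linear substitutions in $(A,B)$ and commutes with the derivation.

\begin{lemma}\label{lem:airy}
No non-zero cubic form in $A,B$ with constant coefficients is the derivative of an element of $\A$.
\end{lemma}

\begin{proof}
The cubic forms make up an irreducible $\SL_2$-module, and those which are derivatives make up a submodule. It therefore suffices to exclude $A^3=g'$ with $g\in\A$.

By projecting, we may assume that $g$ lies in the isotypic component of $\A$ which contains the cubic forms. The derivation is injective on this component, since its kernel in $\A$ is $\CC$. So $g$, like $A^3$, is fixed by the substitutions $B\mapsto B+cA$ and is multiplied by $c^3$ under $(A,B)\mapsto(cA,c^{-1}B)$. The invariants of the first group in $\CC[\SL_2]$ are the polynomials in $A$ and $A'$. Hence
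\[
 g=h_0A^3+h_1A^2A'+h_2A(A')^2+h_3(A')^3,\qquad h_i\in\CC[t].
\]
Comparing coefficients in $g'=A^3$ gives
\[
 h_3'+h_2=0,\qquad h_2'+2h_1+3th_3=0,\qquad h_1'+3h_0+2th_2=0,\qquad h_0'+th_1=1 .
\]
With $h=h_3$, the first three equations yield $h_2=-h'$, $2h_1=h''-3th$ and $6h_0=-h'''+7th'+3h$. The last one becomes
\[
 -h''''+10th''+10h'-9t^2h=6 .
\]
The left side vanishes for $h=0$ and has degree $\deg h+2$ otherwise. So there is no polynomial solution.
\end{proof}

Now let $f=x^2+tx$, and suppose that $\widetilde C\Psi=\lambda\Psi$ with $\Psi,\lambda\in\Lambda$ and $\Psi$ not constant. We derive a contradiction in four steps.

\medskip
\noindent\emph{1. The cofactor is constant.} We have
\[
 \widetilde Ct=1,\qquad\widetilde Cx_j=p_j,\qquad\widetilde Cp_j=tx_j+D_s^j(x_0^2).
\]
Assign the degree $2$ to $t$ and to all $x_j$, and the degree $3$ to all $p_j$. Then $\widetilde C$ raises degrees by at most one. So $\lambda$ has degree at most one, which means that $\lambda\in\CC$.

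\medskip
\noindent\emph{2. Variation of constants.} From now on we use the ordinary degree in the variables $x_j,p_j$, with $t$ of degree zero. We write $\Psi_d$ for the homogeneous components of $\Psi$. We have $\widetilde C=C_0+C_1$, where
\[
 C_0=\partial_t+\sum_j\bigl(p_j\partial_{x_j}+tx_j\partial_{p_j}\bigr),\qquad
 C_1=\sum_jD_s^j(x_0^2)\,\partial_{p_j}.
\]
Here $C_0$ preserves the degree and $C_1$ raises it by one. We extend the coefficients from $\CC[t]$ to $\A$ and make the invertible linear substitution
\[
 x_j=A\alpha_j+B\beta_j,\qquad p_j=A'\alpha_j+B'\beta_j .
\]
Then $C_0\alpha_j=C_0\beta_j=0$, so that $C_0$ simply differentiates the coefficients in $\A$.

For $h\in\CC[\alpha_0,\beta_0]$, let
\[
 H_h=\sum_j\Bigl(D_s^j\Bigl(\frac{\partial h}{\partial\alpha_0}\Bigr)\partial_{\beta_j}
 -D_s^j\Bigl(\frac{\partial h}{\partial\beta_0}\Bigr)\partial_{\alpha_j}\Bigr)
\]
be its prolonged Hamiltonian field. The derivation $C_1$ commutes with $D_s$ and satisfies $C_1\alpha_0=-Bx_0^2$ and $C_1\beta_0=Ax_0^2$. It is thus the field of the Hamiltonian $\frac13(A\alpha_0+B\beta_0)^3$, that is,
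\begin{equation}\label{eq:C1}
 C_1=\frac13\sum_{i=0}^3\binom3iA^iB^{3-i}\,H_{\alpha_0^i\beta_0^{3-i}} .
\end{equation}

\medskip
\noindent\emph{3. The lowest component.} The lowest non-zero component of $\Psi$ is an eigenvector of $C_0$ with eigenvalue $\lambda$. A non-zero coefficient $e\in\A$ of it therefore satisfies $e'=\lambda e$. The Galois group preserves the line $\CC e$ and has no non-trivial characters. So $e\in\CC(t)$, and hence $\lambda=0$.

It follows that $\Psi_0$ is a constant, which we subtract. Let $\Psi_d$ with $d\geq1$ now be the lowest non-zero component. In the degrees $d$ and $d+1$, the equation $\widetilde C\Psi=0$ reads
\[
 C_0\Psi_d=0,\qquad C_1\Psi_d=-C_0\Psi_{d+1}.
\]
By the first equation, $\Psi_d$ is a polynomial in the $\alpha_j,\beta_j$ with constant coefficients. By the second, every coefficient of $C_1\Psi_d$ is the derivative of an element of $\A$. According to \eqref{eq:C1}, these coefficients are cubic forms in $A,B$ over $\CC$, so they vanish by Lemma~\ref{lem:airy}. As the four products $A^iB^{3-i}$ are linearly independent, we conclude that $H_h\Psi_d=0$ for every cubic form $h$.

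\medskip
\noindent\emph{4. There is no such invariant.} The polynomials $h$ with $H_h\Psi_d=0$ form a Lie algebra under the Poisson bracket $\{g,h\}=H_gh$. We have
\[
 \{\alpha_0^3,\alpha_0^i\beta_0^j\}=3j\,\alpha_0^{i+2}\beta_0^{j-1},\qquad
 \{\beta_0^3,\alpha_0^i\beta_0^j\}=-3i\,\alpha_0^{i-1}\beta_0^{j+2}.
\]
Every monomial of degree at least four has an exponent at least two. By induction, the algebra therefore contains all monomials of degree at least three.

Choose $r$ such that $\Psi_d$ involves only variables with index $j\leq r$. The Hamiltonians $h=\alpha_0^{m+1}$ give the equations
\[
 \sum_{j=0}^rD_s^j(\alpha_0^m)\,\frac{\partial\Psi_d}{\partial\beta_j}=0,\qquad 2\leq m\leq r+2 .
\]
The determinant of this system is the Wronskian of $\alpha_0^2,\dots,\alpha_0^{r+2}$ with respect to $D_s$. It is non-zero, because these elements are linearly independent over the constants. Thus $\Psi_d$ involves no $\beta_j$. The Hamiltonians $\beta_0^{m+1}$ show in the same way that it involves no $\alpha_j$. This contradicts $d\geq1$ and completes the proof. \qed

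\end{document}
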